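\documentclass[english,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\dec}{\mathrm{dec}}
\allowdisplaybreaks

\begin{document}

\title{Exponential Separation of Information and Communication on Short Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of compressing a two-party protocol to its internal
information cost $I$. It is known that $2^{\Omega(I)}$ bits of communication
can be necessary, but the known examples have inputs so long that the lower
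bound is only $O(\log\log N)$, where $N$ is the input length. They leave open
whether $\mathrm{poly}(I,\log N)$ bits always suffice. We show that the answer
is no. We construct a search problem with $N$-bit inputs and outputs that can
be solved with information cost $O(\sqrt{\log N})$, but requires
$2^{\Omega(\sqrt{\log N})}$ bits of communication. The gap is the largest
possible, and the input length is quasi-polynomial in the communication lower
bound instead of doubly exponential. The same gap holds between amortized and
one-shot communication, and in the worst-case model with a promise on the
inputs. The low-information protocol hides one meaningful symbol among i.i.d.\
decoys and uses feedback to decide where to put it, an idea reminiscent of the
secret key agreement scheme of Li and Anantharam.
\end{abstract}

\section{Introduction}

The interactive compression problem goes back to Chakrabarti, Shi, Wirth and
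Yao~\cite{cswy}, and in the form considered here to Barak, Braverman, Chen and
Rao~\cite{bbcr}. Alice and Bob hold correlated inputs and run a protocol from
which they learn $I$ bits about each other's inputs. They would like to achieve
the same effect while exchanging about $I$ bits. Braverman and Rao~\cite{br}
showed that this is possible, per instance, in the limit of many independent
instances. For a single instance, $2^{O(I)}$ bits suffice~\cite{braverman}.
Much better bounds are known when the inputs are
independent~\cite{kol,sherstov}, or when the protocol also reveals little to
an outside observer~\cite{bbcr,bk}.

Ganor, Kol and Raz showed that the exponential loss cannot be avoided in
general, first for a search problem~\cite{gkr14} and then for a partial Boolean
function~\cite{gkr15}. Rao and Sinha~\cite{rs} gave a simpler example, and the
separation has been extended to external information~\cite{gkr16} and to
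quantum communication~\cite{atyy}. In these examples the inputs are tables
indexed by the vertices of a very deep tree. Their length $N$ is at least
doubly exponential in the communication lower bound, which is therefore
$O(\log\log N)$.

In communication complexity, a cost that is polylogarithmic in $N$ is regarded
as efficient. The examples above thus do not tell us whether information and
communication differ on the usual scale. This leads to the question
\begin{equation}
\text{can every protocol be simulated with }\mathrm{poly}(I,\log N)
\text{ bits of communication?}\label{eq:question}
\end{equation}
A positive answer would mean that every problem with an efficient amortized
protocol has an efficient one-shot protocol. It would also let one replace
information by communication, at a polynomial loss, in the recent XOR, product
and composition theorems that are stated in terms of information
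complexity~\cite{sherstov26,suruga,sawettamalya}. To our knowledge,
\eqref{eq:question} has remained open.

Our protocol resembles the one-shot secret key agreement scheme of Li and
Anantharam~\cite{la}. There Alice publishes her sample inside a long list of
i.i.d.\ decoys, and Bob's feedback tells her when to stop thinning the list.
The discussion can be enormous, but what it leaks is controlled, and the timing
of the feedback costs only a logarithmic amount. We use two similar devices for a
different purpose. Alice hides one meaningful symbol in a long string of
decoys, and Bob's feedback, which she can almost entirely predict, tells her
where to put it. Hiding a location along a random path is also central
to~\cite{hard,gkr14,gkr16,rs}, the closest earlier works. To dispense with
their large tables we borrow three further ideas: Reed--Muller noise from the
short code~\cite{short}, hashing of prefixes as in tree codes~\cite{schulman},
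and decodable probabilistically checkable proofs~\cite{bfl,mr,dh}.

We answer \eqref{eq:question} in the negative, by a search problem with
information cost $O(\sqrt{\log N})$ and communication complexity
$2^{\Omega(\sqrt{\log N})}$. Here $N$ bounds the length of the output as well
as that of the inputs.

Section~\ref{sec:formulation} describes the model. Section~\ref{sec:main}
states and proves the separation. Section~\ref{sec:many} deduces a gap between
amortized and one-shot communication, and Section~\ref{sec:prior} gives a
version that does not depend on an input distribution.

\subsection*{Notation}

Logarithms are binary, and $[a:b]$ is the set of integers from $a$ to $b$. The
field with $2^{d}$ elements is $\FF_{2^{d}}$, which we identify with
$\FF_2^{d}=\{0,1\}^d$ through a fixed basis. The indicator function of a set
$H$ is $\mathbf{1}_H$, and $(a)_+:=\max\{a,0\}$. Relative entropy is
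$D(\cdot\Vert\cdot)$. A family of random variables is $d$-wise independent if
any $d$ of them are independent. Unless a variable is named, the degree of a
polynomial is its total degree. We often use the fact that a nonzero polynomial
of degree $\delta$ vanishes with probability at most $\delta/s$ when its
variables are chosen independently and uniformly from sets of size at least
$s$.

\section{Problem Formulation\label{sec:formulation}}

A \emph{search problem} consists of a relation $\mathcal{R}$ on triples
$(x,y,o)$ and a distribution of the input pair $(X,Y)$. It has \emph{size} at
most $N$ if each of $x,y,o$ is a string of at most $N$ bits. Alice observes $X$
and Bob observes $Y$. They exchange bits, possibly using public and private
randomness, and the transcript so far determines who speaks next. At the end
Alice produces an output $o$. The protocol \emph{succeeds} if
$(X,Y,o)\in\mathcal{R}$.

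The communication of a protocol is the largest number of bits that it can
exchange. We write $\CC_\epsilon(\mathcal{R})$ for the least communication of a
protocol that succeeds with probability at least $1-\epsilon$. If $\Pi$ is the
transcript of a protocol $\pi$, including any public randomness, the
\emph{internal information cost} of $\pi$ is
\[
\IC(\pi):=I(X;\Pi|Y)+I(Y;\Pi|X).
\]
For any conditional distributions $q_{\Pi|Y}$ and $q'_{\Pi|X}$, nonnegativity
of relative entropy gives
\begin{equation}
\IC(\pi)\le\EE[\Delta(X,Y)],\qquad
\Delta(x,y):=D(p_{\Pi|x,y}\Vert q_{\Pi|y})+D(p_{\Pi|x,y}\Vert q'_{\Pi|x}).
\label{eq:reference}
\end{equation}
We also use the rectangle property: the inputs on which a deterministic
protocol produces a given partial transcript $\tau$ form a product set
$\mathcal{X}_\tau\times\mathcal{Y}_\tau$.

\medskip

A simple example shows what decoys can and cannot do. Suppose that Alice holds
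a time $t\in[1:T]$ and a symbol $c\in\{0,1\}^k$. She sends a string $\omega$ of
$T$ symbols in which $\omega_t=c$ and the other symbols are i.i.d.\ uniform.
Comparing with the uniform distribution in \eqref{eq:reference} shows that this
reveals at most $k$ bits, however large $T$ is. But the message is easy to
compress by rejection sampling~\cite{hjmr}. The parties draw a public list of
uniform strings, and Alice names the first one with $\omega_t=c$.

In our construction, Alice has many pairs $(t,c)$. Which pairs she may use
depends on Bob's input, and also on the decoys she has already sent. Replacing
$\omega$ by another string from a list then changes the usable pairs, and
neither party alone can tell which string of the list will do.

\section{Main Results\label{sec:main}}

Our main result is an exponential separation for a problem whose size is
quasi-polynomial in its communication lower bound.

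\begin{thm}\label{thm:main}
For every sufficiently large even $k$, there is a search problem
$\mathcal{R}_k$ of size at most $2^{9k^2}$ with the following properties.
\begin{enumerate}
\item Some protocol $\pi_k$ succeeds with probability at least $9/10$ and has
$\IC(\pi_k)\le18k+32$. Alice's output in $\pi_k$ is a function of her input and
the transcript.
\item Every protocol with communication at most $\ell$ succeeds with
probability at most $8(\ell+k)^2\,2^{-k}$. In particular,
\[
\CC_{2/3}(\mathcal{R}_k)\ge 2^{k/2}/5-k.
\]
\end{enumerate}
\end{thm}

Taking $k$ to be the largest even integer not exceeding $\sqrt{\log N}/3$
expresses the result in terms of the size.

\begin{cor}\label{cor:size}
For every sufficiently large $N$, there is a search problem $\mathcal{R}$ of
size at most $N$ that is solved with probability at least $9/10$ by a protocol
$\pi$, where
\[
\IC(\pi)\le6\sqrt{\log N}+32,\qquad
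\CC_{2/3}(\mathcal{R})\ge2^{\frac16\sqrt{\log N}-4}.
\]
\end{cor}

Suppose that a simulation gives Alice a transcript whose joint distribution
with $(X,Y)$ is within total variation distance $1/2$ of that under $\pi$. Then
she solves $\mathcal{R}$ with probability at least $2/5$, so the lower bound
applies to the simulation. This answers \eqref{eq:question}. It rules out even
a general simulation with $2^{o(I)}\cdot2^{o(\sqrt{\log N})}$ bits.

By~\cite{braverman}, the exponential gap in Theorem~\ref{thm:main} is optimal
up to the constant in the exponent. The size cannot be smaller than
$2^{\Omega(k)}$, since Bob can send his input. We do not know whether size
$2^{O(k)}$ is attainable. Also, our example is a search problem, as
in~\cite{gkr14,gkr16}, and we do not obtain a separation for Boolean functions
with short inputs.

To prepare for the proof, we isolate a game with independent inputs. It is a
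relative of set intersection under a product distribution~\cite{bfs}. We will
show that any short protocol for $\mathcal{R}_k$ must in effect win this game.

\begin{defn}[Matching game]
Let $\mathcal{Z}$ be a finite set. Alice observes a random function
$C:\mathcal{Z}\to\{0,1\}^k$ whose values are uniform and $d$-wise independent.
Bob observes a random variable $Y$, independent of $C$, which determines a set
$H\subseteq\mathcal{Z}$ and a function $K:\mathcal{Z}\to\{0,1\}^k$. The events
$\{z\in H\}$ have probability $2^{-k}$ and are $d$-wise independent. Nothing is
assumed about $K$. We call $z$ a \emph{match} if $z\in H$ and $C(z)=K(z)$. The
parties win if Alice outputs a match.
\end{defn}

\begin{lem}\label{lem:game}
If $\ell+k\le d$, a deterministic protocol with communication at most $\ell$
wins the matching game with probability at most $(5+8\ell(\ell+k))2^{-k}$.
\end{lem}

\begin{IEEEproof}
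Let $\lambda=\ell+k$ and $\rho=4\cdot2^{-k}$. We begin with a factorial moment
estimate of the kind used in~\cite{sss}. Let $(J_z)$ be $d$-wise independent
indicators with mean $2^{-k}$, let $E$ be an event of probability at least
$2^{-\lambda}$, and let $S=\{z:\PP\{J_z=1|E\}\ge\rho\}$. We claim that
\begin{equation}
\mu:=\sum_{z\in S}\PP\{J_z=1|E\}\le2\lambda.\label{eq:heavy}
\end{equation}
Indeed, $W=\sum_{z\in S}J_z$ has $\EE[W]=|S|2^{-k}\le\mu/4$, and
\begin{align*}
(\mu-\lambda)_+^\lambda
&\stackrel{(a)}{\le}\EE\bigl[(W-\lambda)_+^\lambda\,\big|\,E\bigr]\\
&\le2^\lambda\,\EE[W(W-1)\cdots(W-\lambda+1)]\\
&\stackrel{(b)}{\le}2^\lambda(\EE[W])^\lambda\le(\mu/2)^\lambda,
\end{align*}
where (a) is Jensen's inequality and (b) uses $\lambda$-wise independence. Thus
$\mu-\lambda\le\mu/2$, which is \eqref{eq:heavy}.

For a partial transcript $\tau$ of positive probability, define
\[
c_\tau(z)=\max_{c}\PP\{C(z)=c\,|\,\tau\},\qquad
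h_\tau(z)=\PP\{z\in H\,|\,\tau\}.
\]
By the rectangle property, $C$ and $Y$ are independent given $\tau$. Hence
\[
\PP\{z\text{ is a match}\,|\,\tau\}\le c_\tau(z)h_\tau(z).
\]
Moreover, a bit sent by Alice does not change $h_\tau$, and a bit sent by Bob
does not change $c_\tau$.

Say that $z$ is \emph{exposed at} $\tau$ if
$\max\{c_\tau(z),h_\tau(z)\}\ge\rho$, and this holds for no proper prefix of
$\tau$. Nothing is exposed at the empty transcript. Call $\tau$ \emph{likely}
if its probability is at least $2^{-\lambda}$. Suppose that $\tau$ is likely and
that its last bit is Alice's. Every $z$ exposed at $\tau$ then has
$h_\tau(z)<\rho\le c_\tau(z)$. Apply \eqref{eq:heavy} with $J_z$ indicating that
$C(z)$ equals a fixed maximizer in the definition of $c_\tau(z)$. We obtain
\[
\PP\{\text{some }z\text{ exposed at }\tau\text{ is a match}\,|\,\tau\}
\le\rho\sum_{z:\,c_\tau(z)\ge\rho}c_\tau(z)\le2\lambda\rho.
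\]
If the last bit is Bob's, the same bound follows with $J_z=\mathbf{1}_H(z)$.
Summing over the $\ell$ possible lengths of $\tau$, the probability that a match
is exposed at a likely prefix of the transcript is at most $2\lambda\rho\ell$.

There are at most $2^\ell$ complete transcripts. So, except with probability
$2^{\ell-\lambda}=2^{-k}$, the complete transcript and all its prefixes are
likely. Finally, given the complete transcript $\tau$, Alice's output $z$ is
independent of $H$, and if it was never exposed then $h_\tau(z)<\rho$. The
probability that her output was never exposed and lies in $H$ is therefore at
most $\rho$. The three bounds add up to $(5+8\ell\lambda)2^{-k}$.
\end{IEEEproof}

\medskip

The string of decoys is far too long to be part of the output. The next lemma
lets Alice output one entry of a table computed from the string, in a form that
can be checked against a single value known to Bob. It is a version of the
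standard manifold-versus-point construction~\cite{bfl,mr,dh}, and we claim no
novelty for it. We include a proof because we need a particular form and a very
small error.

\begin{lem}\label{lem:open}
There is an absolute constant $c_1$ for which the following holds. Let
$2\le n\le m$ and $0<\eta\le1/2$. Let $\mathcal{W}$ be the set of tables
$w:\{0,1\}^n\to\{0,1\}^n$ that occur as outputs of a given NAND circuit with at
most $2^m$ wires. Then there are a finite field $\FF$ of characteristic $2$,
finite sets $\mathcal{U},\mathcal{T},\mathcal{V}$, a set $\mathcal{A}$ of
functions from $\mathcal{T}$ to $\FF$, and maps
\[
\Gamma_{j,u}:\mathcal{T}\to\mathcal{V},\qquad
\dec_{j,u}:\mathcal{A}\to\{0,1\}^n\cup\{\bot\}
\qquad(j\in\{0,1\}^n,\ u\in\mathcal{U})
\]
with the following properties.
\begin{enumerate}
\item Elements of $\FF,\mathcal{U},\mathcal{V},\mathcal{A}$ can be described by
$O(m^4\log(m/\eta))$ bits.
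\item For each $w\in\mathcal{W}$ there is $Q_w:\mathcal{V}\to\FF$ such that, for
all $j$ and $u$, we have $Q_w\circ\Gamma_{j,u}\in\mathcal{A}$ and
$\dec_{j,u}(Q_w\circ\Gamma_{j,u})=w(j)$.
\item For each function $O:\mathcal{V}\to\FF$ there is a list
$\mathcal{W}_O\subseteq\mathcal{W}$ with $|\mathcal{W}_O|\le\eta^{-c_1}$ such
that, for every $j$ and every family $(a_u)_{u\in\mathcal{U}}$ in $\mathcal{A}$,
\begin{equation}
\PP\Bigl\{a_U(\Theta)=O(\Gamma_{j,U}(\Theta)),\ \
\dec_{j,U}(a_U)\notin\{\bot\}\cup\{w(j):w\in\mathcal{W}_O\}\Bigr\}\le2\eta,
\label{eq:sound}
\end{equation}
where $(U,\Theta)$ is uniform on $\mathcal{U}\times\mathcal{T}$.
\end{enumerate}
\end{lem}

\begin{IEEEproof}
We use the following weak form of the line-versus-point theorem of Arora and
Sudan~\cite{as} (see also~\cite{hkss}). There is an absolute constant
$c_0\ge1$ such that, if $0<\eta\le1/2$, $|\FF|\ge(s\delta/\eta)^{c_0}$, and
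$O:\FF^s\to\FF$ satisfies
\begin{equation}
\EE_{v,v'\in\FF^s}\Bigl[\max_{\deg f\le\delta}\
\PP_{\sigma\in\FF}\{f(\sigma)=O(v+\sigma v')\}\Bigr]\ge\eta,\label{eq:ldt}
\end{equation}
then $O$ agrees with a polynomial of degree at most $\delta$ on at least a
fraction $\eta^{c_0}$ of $\FF^s$. Here $v,v',\sigma$ are independent and
uniform, and $f$ ranges over univariate polynomials.

Let $r=3m+1$, $\delta=8m$ and $\mathcal{V}=\FF^{r+1}$. Let $|\FF|$ be the least
power of $2$ exceeding $(m/\eta)^{c_2}$, where $c_2$ is an absolute constant
large enough for the estimates below. Fix distinct $e_0,\ldots,e_{8m}\in\FF$.

We first express correctness of a computation as a polynomial identity. Index
the wires by $\{0,1\}^m$, adding unused wires if necessary. Let $\Lambda$ be the
multilinear polynomial on $\FF^{3m}$ whose value at a Boolean point
$(i_1,i_2,i_3)$ indicates whether some gate has inputs $i_1,i_2$ and output
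$i_3$. A polynomial $Q$ on $\mathcal{V}$ of degree at most $\delta$ defines
\[
g(i)=Q(e_0,i,0,\ldots,0)\quad(i\in\FF^m),\qquad
h_l(\xi)=Q(e_l,\xi)\quad(\xi\in\FF^r,\ l\in[1:r]).
\]
Call $Q$ \emph{legal} if the restriction of $g$ to $\{0,1\}^m$ is Boolean and
respects all gates. In that case its values on the output wires form a table in
$\mathcal{W}$. Write $\xi=(i_1,i_2,i_3,\xi_r)$ with $i_1,i_2,i_3\in\FF^m$. We say
that $Q$ \emph{passes at} $\xi$ if
\begin{equation}
\xi_r\Lambda(i_1,i_2,i_3)\bigl(g(i_3)-1+g(i_1)g(i_2)\bigr)
+(1-\xi_r)g(i_1)\bigl(g(i_1)-1\bigr)
=\sum_{l=1}^{r}(\xi_l^2-\xi_l)h_l(\xi).\label{eq:test}
\end{equation}
If $Q$ is not legal, \eqref{eq:test} fails at some Boolean point. Both sides
have degree at most $20m$, so $Q$ then passes at a uniform $\xi$ with
probability at most $20m/|\FF|$.

Conversely, let $w\in\mathcal{W}$, and let $g$ be the multilinear extension of
the wire values in a computation of $w$. The left side of \eqref{eq:test} has
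degree at most $5m+1$ and vanishes on $\{0,1\}^r$. Successive division by the
polynomials $\xi_l^2-\xi_l$ leaves a multilinear remainder that vanishes on
$\{0,1\}^r$ and is therefore zero. This gives polynomials $h_l$ of degree at
most $5m-1$ for which \eqref{eq:test} is an identity. Interpolating
$g(i_1),h_1(\xi),\ldots,h_r(\xi)$ at $e_0,\ldots,e_r$ in the first variable gives
a legal polynomial $Q_w$, of degree at most $r+5m-1=\delta$, that passes
everywhere.

We now define the maps. The test at $\xi$ reads $Q$ at $r+3$ points, and the
entry of the table at $j$ is read from $n$ further points. Call these points
$p_1,\ldots,p_q$, where $q=r+3+n\le8m$. Let $\gamma_{j,\xi}:\FF\to\mathcal{V}$ be
the curve of degree less than $q$ with $\gamma_{j,\xi}(e_l)=p_l$. Put
$\mathcal{U}=\FF^r\times\mathcal{V}^2$ and
$\mathcal{T}=\FF\times(\FF\setminus\{0\})\times\FF$. For $u=(\xi,u_1,u_2)$, let
\[
\Gamma_{j,u}(\sigma_0,\sigma_1,\sigma_2)
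=\gamma_{j,\xi}(\sigma_0)+\sigma_1u_1+\sigma_2u_2.
\]
Let $\mathcal{A}$ consist of the polynomials in $(\sigma_0,\sigma_1,\sigma_2)$ of
degree at most $\delta q$ in $\sigma_0$ and at most $\delta$ in each of
$\sigma_1,\sigma_2$. These are determined by their values on $\mathcal{T}$. To
compute $\dec_{j,u}(a)$, use $a(e_l,0,0)$ in place of $Q(p_l)$. If these values
satisfy \eqref{eq:test} and the last $n$ of them are bits, return those bits.
Otherwise return $\bot$. Properties 1 and 2 follow.

For property 3, let $\kappa=\eta^{c_0}/2$. Let $\mathcal{Q}$ be the set of
polynomials of degree at most $\delta$ that agree with $O$ on at least a fraction
$\kappa$ of $\mathcal{V}$. If $\mathcal{Q}$ had $J=\lceil2/\kappa\rceil$ distinct
members, inclusion--exclusion would give $1\ge J\kappa-J^2\delta/|\FF|>1$. Hence
$|\mathcal{Q}|\le2/\kappa\le\eta^{-c_1}$ with $c_1=c_0+2$. Let $\mathcal{W}_O$
consist of the tables of the legal members of $\mathcal{Q}$. Let
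$E\subseteq\mathcal{V}$ be the set on which $O$ agrees with some member of
$\mathcal{Q}$, and write $V=\Gamma_{j,U}(\Theta)$. We claim that
\begin{equation}
\PP\{a_U(\Theta)=O(V),\ V\notin E\}<\eta.\label{eq:unexplained}
\end{equation}
Suppose not. Define $O'(v)=O(v)$ for $v\notin E$, and $O'(v)=v_1^{\delta+1}$ for
$v\in E$. Since $\sigma_1\ne0$, the line
$\sigma_2\mapsto\Gamma_{j,U}(\sigma_0,\sigma_1,\sigma_2)$ has an independent
uniform base point and direction. Along this line $a_U$ is a polynomial of degree
at most $\delta$, chosen independently of $\sigma_2$. So $O'$ satisfies
\eqref{eq:ldt}, and some $Q$ of degree at most $\delta$ agrees with $O'$ on at
least a fraction $2\kappa$ of $\mathcal{V}$. The points of agreement inside $E$
form a fraction at most $(\delta+1)/|\FF|<\kappa$. Thus the points outside $E$ at
which $Q$ agrees with $O$ form a fraction greater than $\kappa$. Then
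$Q\in\mathcal{Q}$, and these points belong to $E$, a contradiction.

If the event in \eqref{eq:sound} occurs and $V\in E$, then $a_U(\Theta)=Q(V)$ for
some $Q\in\mathcal{Q}$. Fix $Q$. The probability that $a_U$ and
$Q\circ\Gamma_{j,U}$ are distinct polynomials that agree at $\Theta$ is at most
$\delta(q+2)/(|\FF|-1)$. If they are the same polynomial, the condition on
$\dec_{j,U}(a_U)$ implies that $Q$ passes at $\xi$ and is not legal. This has
probability at most $20m/|\FF|$. The sum of these bounds over $\mathcal{Q}$ is
$O(m^2\eta^{-c_1}/|\FF|)$, which is at most $\eta$. Together with
\eqref{eq:unexplained}, this proves \eqref{eq:sound}.
\end{IEEEproof}

\medskip

We now construct $\mathcal{R}_k$. Alice has a symbol $C(z)$ for each of
exponentially many labels $z$, and Bob has a sparse set $H$ of labels. A label
can be used only at one time, and only if the string sent before that time
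passes a hash test. Bob knows the time and the test for every label outside $H$,
but not for the labels in $H$. The goal is to place the symbol of some label in
$H$. Set
\[
d=2^k,\qquad L=2^{k/2},\qquad T=2^d,\qquad p=2^{k+4-d},\qquad
\mathcal{Z}=\FF_{2^d}.
\]

\emph{Strings and slots.} A \emph{string} is a sequence
$\omega=(\omega_1,\ldots,\omega_T)$ of symbols in $\{0,1\}^k$. We regard symbols
as elements of $\FF_{2^{2d}}$ by padding with zeros. A \emph{slot} is a tuple
$(t,\alpha,\beta,\gamma)\in[1:T]\times\FF_{2^{2d}}^3$, and $t$ is its
\emph{time}. We identify the set of slots with $\FF_2^{7d}$. The slot
\emph{fires} on $\omega$ if the first $d-k-4$ bits of
\[
\gamma+\beta\sum_{i<t}\omega_i\alpha^i
\]
are zero. This depends only on the symbols before time $t$. A uniform slot fires
on a fixed string with probability $p$, even when its time is given.

A slot is a \emph{conflict} for two strings $\omega,\omega'$ if it fires on both
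and $\omega_t\ne\omega'_t$ at its time $t$. For fixed $\omega\ne\omega'$, we have
\begin{equation}
\PP\{\text{a uniform slot is a conflict for }\omega,\omega'\}\le3p^2.
\label{eq:conflict}
\end{equation}
To see this, let $t_0$ be the first time at which the strings differ. A conflict
requires $t\ge t_0$, and the case $t=t_0$ contributes at most $p/T\le p^2$. If
$t>t_0$, the two sums $\sum_{i<t}\omega_i\alpha^i$ and
$\sum_{i<t}\omega'_i\alpha^i$ are equal with probability at most
$T2^{-2d}\le p$. When they differ, the two hash values are independent and
uniform over the choice of $(\beta,\gamma)$. This case contributes at most
$2p^2$.

\emph{Symbols and labels.} Take a uniform polynomial of degree less than $d$ over
$\FF_{2^d}$, and let $C(z)$ be the first $k$ bits of its value at $z$. Let $C'$
be an independent copy of $C$, and let $H=\{z:C'(z)=0\}$. Each of $C$ and $H$ is
described by $d^2$ bits, and they have the independence properties required in
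the matching game.

\emph{Schedules.} Let $\psi(z)=(1,z,\ldots,z^{d-1})\in\FF_2^{d^2}$. Let
$\mathcal{P}$ be the $\FF_2$-vector space of maps from $\mathcal{Z}$ to
$\FF_2^{7d}$ whose coordinates are polynomials of degree at most $k$ in the bits
of $\psi(z)$. A member of $\mathcal{P}$ assigns a slot to every label. We
represent the members of $\mathcal{P}$ by distinct strings of length
\[
n:=7d(d^2+1)^k=2^{2k^2+O(k)}.
\]
Each bit of $C'(z)$ is linear in $\psi(z)$, so
$\mathbf{1}_H(z)=\prod_{i=1}^k(1+C'(z)_i)$ has degree at most $k$ in $\psi(z)$.
Choose $F\in\mathcal{P}$ and $R\in\FF_2^{7d}$ uniformly, with $F,R,C,H$
independent, and set
\[
G=F+R\,\mathbf{1}_H\in\mathcal{P}.
\]
We use three facts about these schedules.
\begin{itemize}
\item[(S1)] $F(z)=G(z)$ for every $z\notin H$.
\item[(S2)] The slots $F(z)$ are uniform and pairwise independent. This is
because $\mathcal{P}$ contains all $\FF_2$-affine maps of $z$.
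\item[(S3)] Given $(G,H)$, the slot $F(z)$ is uniform for each $z\in H$. Indeed,
$G$ is uniform on $\mathcal{P}$ for every value of $(R,H)$. Hence $R$ is
independent of $(G,H)$, and $F(z)=G(z)+R$.
\end{itemize}

\emph{Tables.} For a string $\omega$ and $f\in\mathcal{P}$, let $w_\omega(f)$ be
the list of all pairs $(z,\omega_t)$ such that the slot $f(z)$ fires on $\omega$
and has time $t$. If there are more than $2^{2k}$ such pairs, let $w_\omega(f)$
be empty. Let it also be empty at indices in $\{0,1\}^n$ that represent no member
of $\mathcal{P}$. Each list can be encoded in $n$ bits. The entire table
$w_\omega$ is computed from $\omega$ by a circuit with $2^{n+O(d)}n^{O(1)}$
wires, which is at most $2^{2n}$ for large $k$. Apply Lemma~\ref{lem:open} to
this circuit with $m=2n$ and $\eta=2^{-7L}$.

\emph{The problem.} Let $(U,\Theta)$ be uniform on
$\mathcal{U}\times\mathcal{T}$, and let $M$ be a uniform $\FF_2$-linear map from
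$\FF$ to $\{0,1\}^k$. They are independent of each other and of $(F,R,C,H)$. Put
$V=\Gamma_{F,U}(\Theta)$. The inputs are
\[
X=(F,C,U),\qquad Y=(G,H,V,M).
\]
An output $(z,a,b)\in\mathcal{Z}\times\mathcal{A}\times\{0,1\}^k$ is correct if
\begin{itemize}
\item[(R1)] $z\in H$,
\item[(R2)] $\dec_{F,U}(a)$ encodes a list containing the pair $(z,C(z))$, and
\item[(R3)] $M(a(\theta))=b$ for every $\theta\in\mathcal{T}$ with
$\Gamma_{F,U}(\theta)=V$.
\end{itemize}
This defines $\mathcal{R}_k$. The next lemma gives the protocol with decoys.

\begin{lem}\label{lem:upper}
For large $k$, there is a protocol $\pi_k$ for $\mathcal{R}_k$ that succeeds with
probability at least $9/10$, in which Alice's output is a function of $X$ and the
transcript. For suitable $q,q'$ in \eqref{eq:reference}, it satisfies
$\EE[\Delta(X,Y)]\le18k+32$.
\end{lem}

\begin{IEEEproof}
Alice sends a string $\omega$ one symbol at a time. At time $t$, Bob first
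announces the set
\[
B_t=\{z\notin H:\ G(z)\text{ has time }t\text{ and fires on }\omega\}.
\]
Alice privately computes
\[
A_t=\{z\in\mathcal{Z}:\ F(z)\text{ has time }t\text{ and fires on }\omega\}.
\]
Both sets depend on $\omega$ only through the symbols already sent. By (S1), we
have $B_t\subseteq A_t$ and $A_t\setminus B_t=A_t\cap H$. At the first time that
$A_t\setminus B_t$ is nonempty, Alice takes its first element $z^*$ in a fixed
order and sends $\omega_t=C(z^*)$. At every other time she sends a decoy, which
is a fresh uniform symbol drawn with private randomness. After time $T$, Bob
sends $b=M(Q_{w_\omega}(V))$, and Alice outputs
\[
(z^*,\ Q_{w_\omega}\circ\Gamma_{F,U},\ b).
\]
If she has found no $z^*$, she gives a fixed output.

The function $C$ is independent of all the other random choices, and it is
consulted at most once while $\omega$ is being sent. Hence, given $(F,H)$ and the
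earlier symbols, each symbol is uniform. So $\omega$ is uniform and independent
of $(F,H)$. Let $W$ be the number of labels $z$ for which $F(z)$ fires on
$\omega$, and let $W_H$ be the number of these that lie in $H$. Then
\[
\EE[W]=2^dp=2^{k+4},\qquad\EE[W_H]=16.
\]
By property 2 of Lemma~\ref{lem:open}, the output is correct whenever $W_H\ge1$
and $W\le2^{2k}$. Given $\omega$, the count $W_H$ has mean $16$ and is a sum of
pairwise independent indicators, by (S2) and the independence of $F$ and $H$. The
inequalities of Chebyshev and Markov bound the failure probability by
$1/16+2^{4-k}\le1/10$.

It remains to choose $q$ and $q'$. Under $q_{\Pi|Y}$, let Bob follow the
protocol and let all of Alice's symbols be uniform. At most one of her actual
symbols is not a decoy, so
\[
\log\frac{p(\Pi|X,Y)}{q(\Pi|Y)}\le k.
\]
Under $q'_{\Pi|X}$, let Alice follow the protocol, let $B_t$ be obtained by
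deleting each element of $A_t$ independently with probability $2^{-k}$, and let
$b$ be uniform. Bob's actual messages are determined by $Y$ and $\omega$, and the
probabilities of Alice's symbols cancel. Therefore
\begin{align*}
\EE\Bigl[\log\frac{p(\Pi|X,Y)}{q'(\Pi|X)}\Bigr]
&=k\,\EE[W_H]+\EE[W-W_H]\log\frac{1}{1-2^{-k}}+k\\
&\le16k+2^{k+4}\cdot2^{1-k}+k\;=\;17k+32.
\end{align*}
Adding the two bounds proves the lemma.
\end{IEEEproof}

\medskip

We turn to the lower bound.

\begin{lem}\label{lem:lower}
For large even $k$, every protocol for $\mathcal{R}_k$ with communication at most
$\ell$ succeeds with probability at most $8(\ell+k)^22^{-k}$.
\end{lem}

\begin{IEEEproof}
The bound is trivial for $\ell>L$, so assume $\ell\le L$. By fixing the
randomness we may assume that the protocol is deterministic. It has at most $2^L$
complete transcripts $\tau$. Let $(z_\tau(X),a_\tau(X),b_\tau(X))$ be Alice's
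output on transcript $\tau$, and let $(z,a,b)$ be her actual output.

The plan is to show that a correct output almost always comes from a list of
$2^{O(L)}$ strings determined by $Y_0:=(G,H)$. Such a list is chosen without
knowledge of the slots of the labels in $H$. It therefore offers at most one
symbol for each of these labels, and the parties are left playing the matching
game.

\emph{Step 1: a list of strings.} Regard $M$ as a uniform binary matrix. For each
$\tau$, $y_0$ and $v$, let $\phi_{\tau,y_0,v}(M)$ be the indicator of
$(y_0,v,M)\in\mathcal{Y}_\tau$. Following the Fourier argument behind the
Goldreich--Levin theorem~\cite{gl}, call $e\in\FF$ \emph{popular} for
$(\tau,y_0,v)$ if $e=0$, or if
\[
\Bigl|\EE_M\bigl[\phi_{\tau,y_0,v}(M)(-1)^{\chi^{\top}Me}\bigr]\Bigr|>2^{-2L}
\quad\text{for some }\chi\in\{0,1\}^k\setminus\{0\}.
\]
Distinct pairs of nonzero vectors $(\chi,e)$ give distinct characters of $M$. By
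Parseval's identity, fewer than $2^{4L}$ nonzero values are popular, so at most
$2^{4L}$ values are popular in all. If $e$ is not popular, then for every
$b'\in\{0,1\}^k$,
\begin{align*}
\EE_M\bigl[\phi_{\tau,y_0,v}(M)\mathbf{1}\{Me=b'\}\bigr]
&=2^{-k}\sum_{\chi}(-1)^{\chi^{\top}b'}\,
\EE_M\bigl[\phi_{\tau,y_0,v}(M)(-1)^{\chi^{\top}Me}\bigr]\\
&\le2^{-k}\,\EE_M[\phi_{\tau,y_0,v}(M)]+2^{-2L}.
\end{align*}
Since $M$ is independent of $(X,Y_0,\Theta)$, we may apply this with
$e=a_\tau(X)(\Theta)$ and $b'=b_\tau(X)$. Multiply by
$\mathbf{1}\{X\in\mathcal{X}_\tau\}$, take expectations, and sum over $\tau$.
Condition (R3) implies $M(a(\Theta))=b$, so
\begin{equation}
\PP\{\text{success, and }a(\Theta)\text{ is not popular for }(\Pi,Y_0,V)\}
\le2^{-k}+2^{-L}.\label{eq:unpopular}
\end{equation}

For each $(\tau,y_0)$, choose functions $O_{\tau,y_0,i}:\mathcal{V}\to\FF$,
$i\in[1:2^{4L}]$, whose values at each $v$ include all values that are popular
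for $(\tau,y_0,v)$. Apply property 3 of Lemma~\ref{lem:open} to each of them, and
for every table in the resulting lists choose one string that produces it. For
fixed $y_0$, let $\mathcal{L}(y_0)$ be the set of these strings over all $\tau$
and $i$. Then
\begin{equation}
|\mathcal{L}(y_0)|\le2^{5L}\eta^{-c_1}=2^{(5+7c_1)L}.\label{eq:listsize}
\end{equation}
Let $E_1$ be the event that $\dec_{F,U}(a)=w_\omega(F)$ for some
$\omega\in\mathcal{L}(Y_0)$. Given $(F,C,Y_0)$, the pair $(U,\Theta)$ is uniform,
and for fixed $\tau$ the answer $a_\tau(X)$ is a function of $U$ alone. If the
protocol succeeds, $a(\Theta)$ is popular, and $E_1$ fails, then the event in
\eqref{eq:sound} occurs with $j=F$, $a_U=a_\tau(X)$ and $O=O_{\tau,Y_0,i}$ for
some $(\tau,i)$. A union bound and \eqref{eq:unpopular} give
\begin{equation}
\PP\{\text{success},\,E_1^{\mathrm{c}}\}
\le2^{-k}+2^{-L}+2^{5L}\cdot2\eta=2^{-k}+2^{-L}+2^{1-2L}.\label{eq:e1}
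\end{equation}

\emph{Step 2: the list has no conflicts.} Let $E_2$ be the event that there is no
$z\in H$ for which $F(z)$ is a conflict for two strings of $\mathcal{L}(Y_0)$.
Given $Y_0$, the list is fixed, and by (S3) the slot $F(z)$ is uniform for each
$z\in H$. By \eqref{eq:conflict} and \eqref{eq:listsize},
\begin{equation}
\PP\{E_2^{\mathrm{c}}\}\le2^{2(5+7c_1)L}\cdot2^d\cdot3p^2
=3\cdot2^{2(5+7c_1)L+2k+8-d}.\label{eq:e2}
\end{equation}

\emph{Step 3: the matching game.} For each label $z'$, take the first string
$\omega\in\mathcal{L}(Y_0)$ on which $F(z')$ fires, and set $K(z')=\omega_t$,
where $t$ is the time of $F(z')$. If there is no such string, set $K(z')=0$.

Suppose that the protocol succeeds and that $E_1$ and $E_2$ occur. By (R2) and
$E_1$, the slot $F(z)$ fires on some string in $\mathcal{L}(Y_0)$ whose symbol at
the time of that slot is $C(z)$. By (R1) and $E_2$, all strings in the list on
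which this slot fires have the same symbol there. Thus $z\in H$ and $K(z)=C(z)$.

Now condition on $(F,U)$. Alice's remaining input $C$ is independent of $Y$, the
distributions of $C$ and $H$ are unchanged, and $K$ is a function of $Y$. The
protocol is therefore a protocol for a matching game. Since
$\ell+k\le L+k\le d$, Lemma~\ref{lem:game} gives
\begin{equation}
\PP\{\text{success},\,E_1,\,E_2\}\le(5+8\ell(\ell+k))2^{-k}.\label{eq:e3}
\end{equation}

Add \eqref{eq:e1}, \eqref{eq:e2} and \eqref{eq:e3}. Since $d=L^2$, the right side
of \eqref{eq:e2} and the terms $2^{-L}+2^{1-2L}$ together are at most $2^{-k}$ for
large $k$. The success probability is then at most
$(7+8\ell(\ell+k))2^{-k}\le8(\ell+k)^22^{-k}$.
\end{IEEEproof}

\medskip

Only the size of the problem remains to be checked.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
We have $m=2n=2^{2k^2+O(k)}$ and $\log(m/\eta)=2^{O(k)}$. By property 1 of
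Lemma~\ref{lem:open}, each of $U$, $V$, $M$ and $a$ is described by
$2^{8k^2+O(k)}$ bits. Each of $F,G,C,H,z,b$ takes at most $n$ bits. So
$\mathcal{R}_k$ has size at most $2^{9k^2}$ for large $k$. Part 1 follows from
Lemma~\ref{lem:upper} and \eqref{eq:reference}. Part 2 follows from
Lemma~\ref{lem:lower}, since success probability $1/3$ requires
$(\ell+k)^2\ge2^k/24$.
\end{IEEEproof}

\section{Solving Many Instances\label{sec:many}}

Suppose that Alice and Bob receive $s$ independent instances of a search problem
$\mathcal{R}$. Let $\CC^{(s)}_\epsilon(\mathcal{R})$ be the least communication
needed to solve each of them with probability at least $1-\epsilon$. The examples
of~\cite{gkr14,gkr15,rs} are consistent with a direct sum theorem of the form
\[
\CC^{(s)}_{1/3}(\mathcal{R})\ge
s\cdot\frac{\CC_{2/3}(\mathcal{R})}{\mathrm{polylog}\,N}
\qquad\text{for all }s,
\]
where $N$ is the size. The next proposition shows that such a theorem is false for
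search problems. It remains false if $\CC_{2/3}(\mathcal{R})$ is replaced by any
fixed positive power of it.

\begin{prop}
For every sufficiently large even $k$,
\[
\limsup_{s\to\infty}\frac1s\,\CC^{(s)}_{1/3}(\mathcal{R}_k)\le180k+320.
\]
Hence amortization can reduce the cost per instance of a problem of size $N$ by a
factor $2^{\Omega(\sqrt{\log N})}$.
\end{prop}

\begin{IEEEproof}
We use the following result of Braverman and Rao~\cite{br}. Given an $r$-round
protocol with information cost $I$, and $\epsilon>0$, there are a simulation and
an event of probability at least $1-r\epsilon$ such that, given the event, both
parties obtain the same correctly distributed transcript and the expected
communication is at most
\[
I+O(\sqrt{rI}+r)+2r\log(1/\epsilon).
\]
Run $s$ independent copies of $\pi_k$ in parallel. This protocol has $r=2T+1$
rounds, regardless of $s$, and information cost at most $s(18k+32)$. With
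$\epsilon=1/(100r)$, the bound above is at most $s(18k+32)+o(s)$. Stop the
simulation if it uses more than ten times this amount. By Markov's inequality, each
instance then fails with probability at most $0.01+0.1+0.1/0.99<1/3$. The last
assertion follows by comparison with part 2 of Theorem~\ref{thm:main}.
\end{IEEEproof}

\section{Removing the Input Distribution\label{sec:prior}}

So far, error and information have been averaged over one input distribution. In
the prior-free setting of~\cite{braverman}, a protocol must be correct on every
allowed input, and its information cost is maximized over all distributions on the
allowed inputs. The bound \eqref{eq:reference} is an average of a quantity defined
for each input, so the separation carries over to this setting.

\begin{prop}
For every sufficiently large even $k$, there is a set $\mathcal{G}$ of inputs of
$\mathcal{R}_k$ with the following properties. The protocol $\pi_k$ succeeds with
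probability at least $2/3$ on every input in $\mathcal{G}$, and its information
cost is at most $90k+160$ under every distribution on $\mathcal{G}$. Every
randomized protocol that succeeds with probability at least $2/3$ on every input
in $\mathcal{G}$ has communication at least $2^{k/2}/5-k$.
\end{prop}

\begin{IEEEproof}
Take $\Delta$ from Lemma~\ref{lem:upper}. Let $\mathcal{G}$ consist of the pairs
$(x,y)$ in the support of $(X,Y)$ on which $\pi_k$ fails with probability at most
$1/3$ and $\Delta(x,y)\le5(18k+32)$. Inequality \eqref{eq:reference} holds under
any input distribution with the same $q$ and $q'$, which gives the bound on the
information cost.

Since $\Delta\ge0$, Markov's inequality and Lemma~\ref{lem:upper} give
\[
\PP\{(X,Y)\in\mathcal{G}\}\ge1-\frac{3}{10}-\frac15=\frac12.
\]
A protocol that succeeds with probability at least $2/3$ throughout $\mathcal{G}$
therefore succeeds with probability at least $1/3$ under the original
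distribution. Part 2 of Theorem~\ref{thm:main} completes the proof.
\end{IEEEproof}

\end{document}
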